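# Microlocal lifts and quantum unique ergodicity without the non-degeneracy hypothesis

Claude

*Autonomous unpublished manuscript*

**Abstract.** Silberman and Venkatesh lifted limits of eigenfunctions on $\Gamma\backslash G/K$ to measures on $\Gamma\backslash G$ invariant under a maximal split torus $A$, compatibly with Hecke operators. They assumed that the distance from the spectral parameter to the walls is comparable to its norm. We construct an equivariant lift for arbitrary sequences. It is $A$-invariant whenever the distance to the walls tends to infinity, however slowly. At bounded distance it is a matrix coefficient of an operator-valued measure covariant under a Levi subgroup, and we prove a rigidity theorem for such measures. For division algebras of prime degree this gives arithmetic quantum unique ergodicity with no condition on the spectral parameters. At bounded distance from the walls it gives quantum unique ergodicity with no Hecke operators.

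## 1. Introduction

Let $G$ be a connected semisimple Lie group with finite centre, $G=NAK$ an Iwasawa decomposition, and $\Gamma$ a lattice. Put $X=\Gamma\backslash G$ and $Y=X/K$, with probability measures $dx$, $dy$ and projection $\mathrm{pr}:X\to Y$. The group acts by $g\cdot x=xg^{-1}$, so that $(g\phi)(x)=\phi(xg)$. Let $\Pi$ be the set of simple roots, $W$ the Weyl group, and $H_0:G\to\mathfrak a$ the Iwasawa projection. The Killing form $(\cdot,\cdot)$ identifies $\mathfrak a^*$ with $\mathfrak a$. Convergence of measures is weak-\*.

An *eigenfunction* is a unit vector $\psi\in L^2(Y)$ that is a joint eigenfunction of the invariant differential operators. It generates an irreducible subrepresentation $\mathcal H_\psi\subset L^2(X)$, and
$$\langle g\psi,\psi\rangle=\varphi_\nu(g)=\int_K e^{(\nu+\rho,H_0(kg))}\,dk .$$
We choose the parameter $\nu$ with $\operatorname{Im}\nu$ dominant. Its real part lies in a fixed bounded set.

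A sequence of eigenfunctions $\psi_n$ has *type* $I\subset\Pi$ if $(\operatorname{Im}\nu_n,\alpha)$ is bounded for $\alpha\in I$ and tends to infinity for $\alpha\in\Pi\setminus I$. Every sequence with $|\nu_n|\to\infty$ has a subsequence of some type $I\ne\Pi$. Put
$$\mathfrak a_I=\bigcap_{\alpha\in I}\ker\alpha,\qquad A_I=\exp\mathfrak a_I,\qquad L=Z_G(\mathfrak a_I).$$

### Previous results

We state the lifting results for simple $G$.

* Silberman and Venkatesh [SV1, Theorem 1.6] constructed an equivariant $A$-invariant lift for *non-degenerate* sequences, those with $(\operatorname{Im}\nu_n,\alpha)\gg|\nu_n|$ for all $\alpha\in\Pi$. They posed the degenerate case as a problem [SV1, §5.2].
* Silberman [Si] treated degenerate sequences, but obtained invariance only under the torus $A_{I_1}$ and its centralizer in $K$. Here $I_1=\{\alpha\in\Pi:(\nu_n,\alpha)=o(|\nu_n|)\}$. He noted that the available measure rigidity theorems do not apply to these measures.
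* For division algebras of prime degree, Silberman and Venkatesh [SV2] proved arithmetic quantum unique ergodicity (QUE), extending Lindenstrauss's theorem in degree two [Li]. Shem-Tov [ST] showed that the Hecke operators at one prime suffice. Both results assume non-degeneracy.
* Without Hecke operators, Anantharaman and Silberman [AS] found a Haar component in certain higher-rank quantum limits. Brooks and Lindenstrauss [BL, Theorem 1.5] proved QUE on compact irreducible quotients of $\mathbb H\times\mathbb H$ when one spectral parameter stays bounded.

### New results

**Theorem A.** *Let $\psi_n$ have type $I\neq\Pi$. Fix $H\in\mathfrak a_I$ with $\alpha(H)>0$ for $\alpha\in\Pi\setminus I$. After passing to a subsequence, there exist $\epsilon_0>0$, an irreducible unitary representation $(\sigma,\mathcal V)$ of $L$ trivial on $A_I$, a $(K\cap L)$-fixed unit vector $v\in\mathcal V$, and a positive linear contraction $T:C_0(X)\to\mathcal B(\mathcal V)$ with*
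$$T(l\phi)=\sigma(l)T(\phi)\sigma(l)^{-1}\qquad(l\in L),\tag{1}$$
*such that the measure $\mu(\phi)=\langle T(\phi)v,v\rangle$ has the following properties.*

1. *The map $\zeta\mapsto\exp(\zeta H)\psi_n\in\mathcal H_{\psi_n}$ extends holomorphically to $|\zeta|<\epsilon_0$. Fix any $0<\epsilon<\epsilon_0$, and let $\tilde\psi_n$ be its value at $\zeta=-i\epsilon$, divided by its norm. Then $|\tilde\psi_n|^2dx\to\mu$.*
2. *$|\psi_n|^2dy\to\mathrm{pr}_*\mu$.*
3. *$\mu$ is invariant under $A_I(K\cap L)$. In particular it is $A$-invariant if the distance from $\operatorname{Im}\nu_n$ to the walls tends to infinity.*
4. *If a bounded operator on $L^2(X)$ commutes with $G$ and has $\psi_n$ as an eigenvector, then $\tilde\psi_n$ is an eigenvector with the same eigenvalue.*

Since $I\subset I_1$, this strengthens the invariance in both [SV1] and [Si]. For example, for $\mathrm{SL}_3(\mathbb R)$ and $\nu=i(t+\log t,\,t-\log t,\,-2t)$ it gives the full two-dimensional torus, whereas [Si] gives a one-dimensional torus.

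To obtain distributions projecting exactly to $|\psi_n|^2dy$, as in [SV1], add to $|\tilde\psi_n|^2dx$ the $K$-invariant lift of $|\psi_n|^2dy-\mathrm{pr}_*(|\tilde\psi_n|^2dx)$, which tends to zero. One may also replace $\tilde\psi_n$ by a nearby unit vector in $U(\mathfrak g_{\mathbb C})\psi_n$.

When $I\neq\emptyset$, an $A$-invariant lift need not exist (§4). In that case the covariance (1) takes its place.

For the next two theorems, let $d\ge3$ be prime, let $\mathbb D$ be a central division algebra of degree $d$ over $\mathbb Q$, and let $\mathcal O\subset\mathbb D$ be an order. Then $\mathbb D\otimes\mathbb R\cong M_d(\mathbb R)$, and the norm-one group $\mathcal O^1$ is a cocompact lattice in $G=\mathrm{SL}_d(\mathbb R)$.

**Theorem B (QUE near the walls, without Hecke operators).** *Let $\Gamma$ be any finite-index subgroup of $\mathcal O^1$. Let $\psi_n$ be any eigenfunctions with $|\nu_n|\to\infty$ and with $\operatorname{Im}\nu_n$ at bounded distance from the union of the walls. Then $|\psi_n|^2dy\to dy$.*

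Such sequences exist for every such $\Gamma$ (§4).

**Theorem C (arithmetic QUE for all sequences).** *Let $\mathcal O$ be maximal, let $\Gamma=\mathcal O^1$, and let $p$ be a prime at which $\mathbb D$ splits. Let $\psi_n$ be eigenfunctions with $|\nu_n|\to\infty$ that are also eigenvectors of the Hecke algebra at $p$. Then $|\psi_n|^2dy\to dy$.*

**Sources of ideas.** Complexified eigenfunctions were used by Bernstein and Reznikov [BR] and, as microlocal lifts, by Zelditch [Ze]. Exploiting a bounded spectral parameter in place of a Hecke operator is an idea of [BL]. The Diophantine argument in Lemma 6 follows [BoL, SV2]. Formula (8) is a version of a known formula for Gaussian channels [PP]. We also adapt the classical virial identity, Patterson's exponentially weighted averages, and the Darmois–Skitovich characterization of Gaussians.

## 2. Proof of Theorem A

### 2.1. An induced model

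Let $P=UL$ be the standard parabolic subgroup with Levi factor $L$, and put $\delta(l)=|\det \operatorname{Ad}(l)|_{\mathfrak u}|$. In this section $\beta$ ranges over the positive roots outside the span of $I$. Thus $\mathfrak u=\bigoplus\mathfrak g_\beta$, and we put $\bar{\mathfrak u}=\bigoplus\mathfrak g_{-\beta}$. The index $j$ ranges over the simple roots $\alpha_j\notin I$, and $\omega_j$ is the corresponding element of the basis dual to $\Pi$.

Write $\nu_n=\eta_n+i\lambda_n$, where $\lambda_n$ is the orthogonal projection of $\operatorname{Im}\nu_n$ to $\mathfrak a_I$. Then $\eta_n$ is bounded, and
$$\lambda_n=\sum_jt_j\omega_j,\qquad t_j=t_j(n)\to\infty,\qquad t_\beta:=(\lambda_n,\beta)\asymp\max\{t_j:\alpha_j\text{ occurs in }\beta\}.$$
Passing to a subsequence, we assume that:

* $\eta_n\to\eta$, and all $t_j\ge1$;
* $t_j/t_\beta$ converges whenever $\alpha_j$ occurs in $\beta$;
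* every root orthogonal to $\operatorname{Im}\nu_n$ lies in the span of $I$.

We use two facts from [Kn, Ch. XVI]. First, unitarity implies $w\nu_n=-\bar\nu_n$ for some $w\in W$. This $w$ fixes $\operatorname{Im}\nu_n$, so it lies in the Weyl group of $L$. Hence $\eta_n$ is orthogonal to $\mathfrak a_I$.

The second fact is reduction to real infinitesimal character [Kn, Theorem 16.10], applied to the adjoint group. Every irreducible unitary representation is unitarily induced from a parabolic subgroup $M'A'N'$, using a unitary character of $A'$ and an irreducible unitary representation of $M'$ with real infinitesimal character.

For $\mathcal H_{\psi_n}$ the inducing representation is spherical, by Frobenius reciprocity. After conjugation by $W$, the parameter of the character is $i\operatorname{Im}\nu_n$. Thus $M'A'$ centralizes $\operatorname{Im}\nu_n$ and is contained in $L$. Inducing up to $L$ shows that the spherical function $\varphi^L_{\nu_n}$ of $L$ is positive definite. So is its twist $\varphi^L_{\eta_n}$ by a unitary character, and so is the locally uniform limit $\varphi^L_\eta$.

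Let $(\sigma_n,\mathcal V_n,v_n)$ and $(\sigma,\mathcal V,v)$ be the irreducible spherical representations associated with $\varphi^L_{\eta_n}$ and $\varphi^L_\eta$. They are trivial on $A_I$.

By their integral formula, the $\varphi^L_{\eta_n}$ have uniformly bounded holomorphic extensions to a fixed complex neighbourhood of $1$. Cauchy's estimates give $\|\sigma_n(E)^kv_n\|^2\le(C|E|)^{2k}(2k)!$ for $E\in\mathfrak l$. Consequently:

$(*)$ The maps $E\mapsto\sigma_n(\exp E)v_n$ have uniformly bounded holomorphic extensions to a fixed ball about $0$ in $\mathfrak l_{\mathbb C}$.

Let $\pi_n$ be the representation of $G$ by right translation on functions $F:G\to\mathcal V_n$ satisfying
$$F(ulg)=\delta(l)^{1/2}e^{i(\lambda_n,H_0(l))}\sigma_n(l)F(g).$$
With a suitable normalization of Lebesgue measure, the norm is
$$\|F\|^2=\int_K\|F(k)\|^2dk=\int_{\bar{\mathfrak u}}\|F(\exp Z)\|^2dZ .$$
Write $g=u\,\ell(g)\kappa(g)$ according to the analytic decomposition $G=U\exp(\mathfrak l\cap\mathfrak p)K$, where $\mathfrak g=\mathfrak k\oplus\mathfrak p$. The $K$-fixed unit vector
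$$F_n(g)=e^{i(\lambda_n,H_0(g))}b_n(g),\qquad b_n(g)=\delta(\ell(g))^{1/2}\sigma_n(\ell(g))v_n,$$
has matrix coefficient $\varphi_{\nu_n}$. Hence there is an intertwining contraction $R_n:\pi_n\to\mathcal H_{\psi_n}$ with $R_nF_n=\psi_n$, isometric on the subrepresentation generated by $F_n$.

Regard $\phi\in C_0(X)$ as a multiplication operator and put $T_n(\phi)=R_n^*\phi R_n$. Then $T_n$ is a positive contraction and
$$T_n(g\phi)=\pi_n(g)T_n(\phi)\pi_n(g)^{-1}.\tag{2}$$

We now rescale each root direction separately. Let $D_n$ act on $\mathfrak g_{\pm\beta}$ by $t_\beta^{-1/2}$, and let $|D_n|$ be its determinant on $\bar{\mathfrak u}$. It commutes with $\operatorname{Ad}L$, being a function of $\operatorname{ad}\lambda_n$. Identify $\pi_n$ with $L^2(\bar{\mathfrak u})\otimes\mathcal V_n$ through the unitary map
$$F\longmapsto\big(Z\mapsto|D_n|^{1/2}F(\exp D_nZ)\big).$$
In this model,
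$$\pi_n(l)=e^{i(\lambda_n,H_0(l))}\,\varpi(l)\otimes\sigma_n(l),\qquad \varpi(l)f(Z)=\delta(l)^{1/2}f(\operatorname{Ad}(l^{-1})Z).\tag{3}$$

### 2.2. The limiting operator

**Lemma 1.** *Along a subsequence there is a positive contraction $T$ satisfying (1) such that, for all $\phi\in C_0(X)$, $f,f'\in L^2(\bar{\mathfrak u})$ and $l,l'\in L$,*
$$\big\langle T_n(\phi)(f\otimes\sigma_n(l)v_n),\,f'\otimes\sigma_n(l')v_n\big\rangle\to\langle f,f'\rangle\,\langle T(\phi)\sigma(l)v,\sigma(l')v\rangle .$$

*Proof.* By separability and equicontinuity, we may assume that the left side always converges. The norms of finite sums $\sum f_i\otimes\sigma_n(l_i)v_n$ converge to those of $\sum f_i\otimes\sigma(l_i)v$. The limits therefore define a positive contraction
$$T_\infty:C_0(X)\to\mathcal B(L^2(\bar{\mathfrak u})\otimes\mathcal V).$$
By (2) and (3), it is equivariant for $\varpi\otimes\sigma$. It remains to show that $T_\infty(\phi)$ has the form $1\otimes T(\phi)$. We may assume $\phi\in C_c^\infty(X)$.

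Let $E\in\mathfrak u\oplus\bar{\mathfrak u}$. Put $Z_n=D_nZ$ and $E_n=e^{\operatorname{ad}Z_n}D_nE$, and use superscripts for components in $\mathfrak u\oplus\mathfrak l\oplus\bar{\mathfrak u}$. Differentiating the right action gives
$$\pi_n(D_nE)=i(\lambda_n,E_n)+d(\delta^{1/2}\sigma_n)(E_n^{\mathfrak l})+\partial_{\Xi_n},\qquad \Xi_n=D_n^{-1}\frac{\operatorname{ad}Z_n}{e^{\operatorname{ad}Z_n}-1}E_n^{\bar{\mathfrak u}} .$$
Since $[\lambda_n,Z_n]=-D_n^{-1}Z$, we also have
$$(\lambda_n,E_n)=-\Big(Z,\;D_n^{-1}\Big[\frac{e^{\operatorname{ad}Z_n}-1}{\operatorname{ad}Z_n}D_nE\Big]^{\mathfrak u}\Big).$$

These expressions are polynomials in $Z$ of bounded degree. In $\Xi_n$ and $(\lambda_n,E_n)$, consider a bracket of $k\ge2$ vectors from $\mathfrak g_{\pm\beta_1},\dots,\mathfrak g_{\pm\beta_k}$ that lands in $\mathfrak g_{\pm\beta}$. It carries the factor $(t_\beta/(t_{\beta_1}\cdots t_{\beta_k}))^{1/2}$, which tends to zero because $t_\beta\le\sum t_{\beta_i}$. Also $E_n^{\mathfrak l}\to0$ locally uniformly in $Z$.

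Using $(*)$, we conclude that for $f\in C_c^\infty(\bar{\mathfrak u})$,
$$\pi_n(D_nE)(f\otimes\sigma_n(l)v_n)=(\Theta_Ef)\otimes\sigma_n(l)v_n+o(1)$$
in norm. Here $\Theta_E=\partial_E$ for $E\in\bar{\mathfrak u}$, and $\Theta_E$ is multiplication by $-i(Z,E)$ for $E\in\mathfrak u$.

By (2), on smooth vectors $[\pi_n(D_nE),T_n(\phi)]=T_n((D_nE)\phi)$, and the right side tends to zero in norm. Thus the bounded form
$$k(f,f')=\langle T_\infty(\phi)(f\otimes\sigma(l)v),f'\otimes\sigma(l')v\rangle$$
satisfies $k(\Theta_Ef,f')+k(f,\Theta_Ef')=0$ for all $E$ and all test functions $f,f'$. Its Schwartz kernel is therefore annihilated by the coordinates of $Z-Z'$ and is invariant under diagonal translations. Hence $k$ is a multiple of $\langle f,f'\rangle$. ∎

### 2.3. The complexified eigenfunction

**Lemma 2.** *There is $\epsilon_0>0$ such that $\zeta\mapsto\pi_n(\exp\zeta H)F_n$ extends holomorphically to $|\zeta|<\epsilon_0$ for all $n$. For each $0<\epsilon<\epsilon_0$ there is a unit vector $f_\epsilon\in L^2(\bar{\mathfrak u})$ such that the normalized value $\tilde F_n$ at $\zeta=-i\epsilon$ satisfies $\|\tilde F_n-f_\epsilon\otimes v_n\|\to0$.*

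*Proof.* **Continuation.** For $k\in K$ put $h_j(k,\zeta)=(\omega_j,H_0(k\exp\zeta H)-\zeta H)$. Then
$$e^{-i\zeta(\lambda_n,H)}F_n(k\exp\zeta H)=\exp\Big(i\sum_jt_jh_j(k,\zeta)\Big)\,b_n(k\exp\zeta H).\tag{4}$$
The functions $h_j$ and $\log\ell(k\exp\zeta H)$ are analytic and vanish at $\zeta=0$. By compactness of $K$ and $(*)$, the expression (4) extends holomorphically to a fixed disc, on which its last factor is uniformly bounded.

Let $w_n\in\pi_n$ be the vector given by (4) at $\zeta=-i\epsilon$. It is a positive multiple of $\tilde F_n$.

**A pointwise bound.** Let $P_j\supset P$ be the maximal parabolic subgroup associated with $\Pi\setminus\{\alpha_j\}$. Let $d_j(g)$ be the distance from $P_jg$ to the base point of $P_j\backslash G$, in a fixed Riemannian metric.

The function $h_j(\cdot,\zeta)$ descends to $(K\cap P_j)\backslash K=P_j\backslash G$ and vanishes at the base point. So does its differential, since $\operatorname{Ad}(a)\mathfrak k$ is orthogonal to $\mathfrak a$ for $a\in A$. Thus $h_j=O(d_j^2)$ uniformly on a disc in $\zeta$. Cauchy's estimates give
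$$h_j(k,\zeta)=-\zeta p_j(k)+O(|\zeta|^2d_j(k)^2),\qquad p_j(k)=(\omega_j-\operatorname{Ad}(k^{-1})\omega_j,\,H).$$

We claim that $p_j\gg d_j^2$. At a maximum of $\xi\mapsto(\xi,H)$ on the orbit $\operatorname{Ad}(K)\omega_j\cong P_j\backslash G$, we have $[\xi,H]=0$. After conjugating by $K\cap L$, which fixes $H$ and $\omega_j$, we may assume $\xi\in\mathfrak a$. Then $\xi=w\omega_j$ for some $w\in W$. The vector $\omega_j-w\omega_j$ is a nonnegative combination of simple roots, and the coefficient of $\alpha_j$ is $\frac12|\omega_j-w\omega_j|^2$. Maximality therefore forces $\xi=\omega_j$.

So $p_j$ is positive away from the base point. Its Hessian there is diagonal in the root directions, with entries that are positive multiples of $(\beta,\omega_j)\beta(H)>0$, where $\beta$ runs over the roots containing $\alpha_j$. This proves the claim.

Consequently, if $\epsilon_0$ is small enough,
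$$\|w_n(k)\|\le C\exp\Big(-c\epsilon\sum_jt_jd_j(k)^2\Big).\tag{5}$$

**Tails.** Let $Z^{(j)}$ be the component of $Z\in\bar{\mathfrak u}$ in the root spaces $\mathfrak g_{-\beta}$ for which $\alpha_j$ occurs in $\beta$. Near $0$, the map $Z\mapsto P_j\exp Z$ is a submersion whose fibre over the base point is $\{Z^{(j)}=0\}$. Hence $d_j(\exp Z)\asymp|Z^{(j)}|$ near $0$.

For $R\ge1$ put $\Omega_n(R)=\{Pg:\sum_jt_jd_j(g)^2\le R\}$. We claim that
$$\operatorname{vol}\Omega_n(R)\ll R^{\dim\mathfrak u/2}|D_n|.\tag{6}$$
Let $J=\{j:t_j\ge C_0R\}$, with $C_0$ a large constant, and let $P_J=\bigcap_{j\in J}P_j$ (equal to $G$ if $J$ is empty). The space $P_J\backslash G$ embeds in $\prod_{j\in J}P_j\backslash G$. So the image of $\Omega_n(R)$ in it lies in a small exponential chart.

The coordinates of this chart are the $Z_\beta\in\mathfrak g_{-\beta}$ with $\beta$ containing some $\alpha_j$, $j\in J$. On the image of $\Omega_n(R)$ they satisfy $|Z_\beta|\ll(R/t_\beta)^{1/2}$. For all other $\beta$ we have $R/t_\beta\gg1$. Multiplying these bounds proves (6).

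The same argument shows that, for fixed $R$ and large $n$, the set $\Omega_n(R)$ is contained in $P\exp(D_n\{|Z|\le C\sqrt R\})$. Summing (5) over the shells $\Omega_n(r+1)\setminus\Omega_n(r)$ and using (6) gives
$$\lim_{R\to\infty}\limsup_{n\to\infty}\int_{|Z|>R}\|w_n(\exp D_nZ)\|^2dZ=0.\tag{7}$$

**The local limit.** By (4), the transformation law and $(*)$,
$$w_n(\exp Z)=\exp\Big(i\sum_jt_jg_j(Z)\Big)\big(e^{-i\epsilon(\rho,H)}v_n+O(|Z|)\big)$$
near $0$, uniformly in $n$, where
$$g_j(Z)=(\omega_j,H_0(\exp Z))+h_j(\kappa(\exp Z),-i\epsilon).$$

Both summands are $O(|Z^{(j)}|^2)$. For the second this was shown above. For the first, the function $(\omega_j,H_0(\cdot))$ on $\exp\bar{\mathfrak u}$ is left invariant under $P_j\cap\exp\bar{\mathfrak u}$ and vanishes to second order at $1$.

Hence $g_j(Z)=q_{j,Z}(Z^{(j)})$ for a smooth family of complex quadratic forms $q_{j,Z}$. Since the ratios $t_j/t_\beta$ converge, $\sum_jt_jg_j(D_nZ)$ converges locally uniformly to a quadratic form $q(Z)$. Together with (7), this shows that $e^{iq}\in L^2(\bar{\mathfrak u})$ and that
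$$w_n(\exp D_nZ)-e^{-i\epsilon(\rho,H)}e^{iq(Z)}v_n\to0\quad\text{in }L^2 .$$
Normalizing proves the lemma. ∎

### 2.4. Completion of the proof

We have $\tilde\psi_n=R_n\tilde F_n$. Lemmas 1 and 2 give assertion 1, with the same limit $\mu$ for every $\epsilon$. Assertion 3 follows from (1). Assertion 4 holds because the operator is scalar on $\mathcal H_{\psi_n}$.

For assertion 2, recall that analytic vectors are dense in the Banach representation $C_0(X)$ [Ne] and are preserved by averaging over $K$. It therefore suffices to test against a $K$-invariant analytic vector $\phi$.

Write $\psi=\psi_n$, and denote the action of $\exp\zeta H$ and its continuation by a superscript $\zeta$. The identity
$$\langle\phi\psi,\psi^{-2\bar\zeta}\rangle=\langle\phi^\zeta\psi^\zeta,\psi^{-\bar\zeta}\rangle$$
holds for real $\zeta$. Both sides are holomorphic, so it holds on a disc independent of $n$.

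Take $\zeta=-i\epsilon$ in this disc, so that $-\bar\zeta=\zeta$. The same identity with $\phi=1$ shows that the $K$-average of $\psi^{2\zeta}$, which is a multiple of $\psi$, equals $\|\psi^\zeta\|^2\psi$. Since $\phi\psi$ is $K$-invariant, we obtain
$$\int\phi\,|\psi_n|^2dx=\int\phi^{-i\epsilon}|\tilde\psi_n|^2dx\longrightarrow\mu(\phi^{-i\epsilon}).$$
The holomorphic function $\zeta\mapsto\mu(\phi^\zeta)$ is constant for real $\zeta$, by assertion 3. So the limit is $\mu(\phi)$. ∎

## 3. Rigidity of covariant measures

In this section $G=\mathrm{SL}_d(\mathbb R)$ and $\Gamma$ are as in Theorem B. Fix $2\le m<d$. Let $S=\mathrm{SL}_m(\mathbb R)$ be the upper left block, and put
$$a_t=\operatorname{diag}\big(e^{(d-m)t/d}1_m,\;e^{-mt/d}1_{d-m}\big).$$
This flow commutes with $S$.

Fix a unitary representation $(\sigma,\mathcal V)$ of $S$ on a separable Hilbert space. Let $v$ be a smooth $\mathrm{SO}(m)$-fixed unit vector that is an eigenvector of the Casimir operator.

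A *covariant measure* on a compact metrizable $S$-space $\mathcal X$ is a positive $S$-equivariant linear map $T:C(\mathcal X)\to\mathcal B(\mathcal V)$. Applying the Riesz theorem to its matrix coefficients extends it, positively and equivariantly, to bounded Borel functions. Bounded pointwise convergence of functions then gives weak operator convergence. In particular, covariant measures can be restricted to invariant Borel sets and pushed forward by equivariant Borel maps.

**Theorem D.** *Let $T$ be a covariant measure on $X$ with $T(a_t\phi)=T(\phi)$ for all $t$ and $\phi$. Then $\mu=\langle T(\cdot)v,v\rangle$ is a multiple of $dx$.*

*Proof of Theorems B and C, assuming Theorem D.* It suffices to show that every subsequence has an equidistributing subsequence. So we may assume that the sequence has a type $I\ne\Pi$ and apply Theorem A. The resulting $\mu$ is a probability measure because $X$ is compact.

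Suppose $I\neq\emptyset$, as is always the case in Theorem B. Then $L$ is a block diagonal group with a block of size $m$, where $2\le m<d$. After reordering coordinates, $S$ is normal in $L$ and $a_t\in A_I$. The Casimir element of $S$ commutes with $K\cap L$, so it preserves the line $\mathbb Cv$ of spherical vectors. Theorem D gives $\mu=dx$.

Suppose $I=\emptyset$ in Theorem C. Then $\mu$ is $A$-invariant and is a limit of the measures $|\tilde\psi_n|^2dx$, where the $\tilde\psi_n$ are Hecke eigenfunctions at $p$. Shem-Tov's theorem [ST, Theorem 1.3] states that, for this $\Gamma$ and $p$, every $A$-invariant probability measure on $X$ that is such a limit equals $dx$.

In both cases, assertion 2 of Theorem A finishes the proof. ∎

The rest of the section proves Theorem D. We first show that an equivariant extension of $T$ to a Grassmannian forces unipotent invariance. We then construct such extensions over the non-Haar ergodic components of $\mu$.

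### 3.1. Unipotent invariance

Since $d$ is prime, every proper unital $\mathbb Q$-subalgebra of $\mathbb D$ is a field of degree $1$ or $d$.

**Lemma 3.** *A finite measure on $X$ invariant under a nontrivial unipotent one-parameter subgroup is a multiple of $dx$.*

*Proof.* By Ratner's theorem [Ra] and [Sh, Proposition 3.2], each ergodic component is the homogeneous measure on a closed orbit $\Gamma\,\mathbf H(\mathbb R)^\circ g$. Here $\mathbf H$ is a connected $\mathbb Q$-subgroup of $\mathrm{SL}_1(\mathbb D)$ containing a conjugate of the unipotent group. In particular $\mathbf H$ is not a torus. It is reductive, because $\mathbb D$ has no nonzero nilpotent elements.

A maximal $\mathbb Q$-torus of $\mathbf H$ lies in the norm-one torus of a subfield of degree $d$. The Galois action on the $d$ embeddings of this field contains a $d$-cycle, which acts irreducibly on the rational character space. So the two tori coincide. The roots of $\mathbf H$ then form a nonempty set of roots $e_i-e_k$ stable under the $d$-cycle. As $d$ is prime, their root spaces generate $\mathfrak{sl}_d$. Thus $\mathbf H=\mathrm{SL}_1(\mathbb D)$. ∎

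**Lemma 4.** *Let $Q\subset S$ be a maximal parabolic subgroup and $T'$ a covariant measure on $X\times S/Q$. Then the projection of $\langle T'(\cdot)v,v\rangle$ to $X$ is a multiple of $dx$.*

*Proof.* We may take $Q$ block upper triangular. Apply Stinespring's construction: complete $C(X\times S/Q)\otimes\mathcal V$ for the positive semidefinite form
$$\langle f\otimes u,f'\otimes u'\rangle=\langle T'(\overline{f'}f)u,u'\rangle .$$
The resulting Hilbert space $\mathcal K$ carries a representation of $C(X\times S/Q)$ and a compatible unitary representation of $S$. The vector $F=1\otimes v$ is a smooth $\mathrm{SO}(m)$-fixed Casimir eigenvector, and $\langle T'(f)v,v\rangle=\langle fF,F\rangle$.

By Mackey's imprimitivity theorem, $\mathcal K=\operatorname{Ind}_Q^S\tau$ for a unitary representation $\tau$ of $Q$, with $C(S/Q)$ acting by multiplication. Its smooth vectors are smooth functions satisfying $F'(qs)=\delta_Q(q)^{1/2}\tau(q)F'(s)$. Put $w=F(1)$, a smooth vector of $\tau$.

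Let $E_i$ be the matrix units spanning the nilradical of $\mathfrak q$. Let $\mathcal C_0$ be the Casimir element of the Levi subalgebra, for the trace form. Modulo $U(\mathfrak s)\mathfrak{so}(m)$, the Casimir element of $S$ equals
$$\mathcal C_0-\sum_i[E_i,E_i^{\mathsf T}]+2\sum_iE_i^2 .$$
The twist by $\delta_Q^{1/2}$ cancels the linear term, up to a scalar. So the symmetric operator $\mathcal C=\tau(\mathcal C_0+2\sum E_i^2)$ satisfies $\mathcal Cw=cw$ with $c$ real.

Choose $H'$ central in the Levi subalgebra with $[H',E_i]=E_i$. Then
$$0=\langle[\tau(H'),\mathcal C]w,w\rangle=-4\sum_i\|\tau(E_i)w\|^2 .$$
Thus $\tau(E_i)w=0$ for every $i$.

For $\phi\in C^\infty(X)$ define $\mu_0(\phi)=\langle(\phi F)(1),w\rangle$. The operator $\phi$ commutes with $C(S/Q)$. Localizing near the base point shows that $\mu_0$ is a positive measure, and that
$$\|(\phi F')(1)\|\le\|\phi\|_\infty\|F'(1)\|$$
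for every smooth vector $F'$. Since $(E_iF)(1)=\tau(E_i)w=0$, we get
$$\mu_0(E_i\phi)=\langle\tau(E_i)(\phi F)(1),w\rangle-\langle(\phi E_iF)(1),w\rangle=0 .$$
By Lemma 3, $\mu_0$ is a multiple of $dx$. Finally, $\langle\phi F,F\rangle=\int_{\mathrm{SO}(m)}\mu_0(k\phi)\,dk$. ∎

### 3.2. Two criteria for null sets

Let $T$ and $\mu$ be as in Theorem D. Put
$$z_x=\lim_{R\to\infty}\frac1R\int_0^R\delta_{a_t\cdot x}\,dt$$
where the limit exists. The map $x\mapsto z_x$ is Borel and $S$-equivariant. If $\hat\mu$ is the image of $\mu$ under it, then $\mu=\int z\,d\hat\mu(z)$ is the ergodic decomposition.

Let $\mathcal Z$ be the Borel set of ergodic $a_t$-invariant probability measures other than $dx$. We must prove that $\hat\mu(\mathcal Z)=0$.

Let $\mathcal P=S/\mathrm{SO}(m)$, with base point $o$ and visual boundary $\partial\mathcal P$. Put $|s|=\operatorname{dist}(o,so)$.

**Lemma 5.**

(a) *Let $\mathcal Z_0\subset\mathcal Z$ be an $S$-invariant Borel set. Suppose there are Borel maps $p_i:\mathcal Z_0\to\operatorname{Prob}(\partial\mathcal P)$ with $p_i(sz)-sp_i(z)\to0$ for all $s$ and $z$. Then $\hat\mu(\mathcal Z_0)=0$.*

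(b) *Let $w:\mathcal Z\to[0,1]$ be Borel. Suppose that for each $z$ we have $\int_{|s|\le R}w(s^{-1}z)\,ds\le e^{o(R)}$ as $R\to\infty$. Then $\{z:\int_Sw(s^{-1}z)\,ds>0\}$ is $\hat\mu$-null.*

*Proof.* (a) Let $X_0=\{x:z_x\in\mathcal Z_0\}$. For $f\in C(X\times\partial\mathcal P)$ put
$$f_i(x)=1_{X_0}(x)\int f(x,c)\,dp_i(z_x)(c).$$
Along a subsequence, $T(f_i)$ converges weakly for every $f$, to $T'(f)$ say. Since $(sf)_i-s(f_i)\to0$ boundedly and pointwise, $T'$ is a covariant measure. The projection of $\langle T'(\cdot)v,v\rangle$ to $X$ is $\mu|_{X_0}$.

The stabilizer of a point of $\partial\mathcal P$ is the stabilizer of a nontrivial flag in $\mathbb R^m$. Taking the first subspace of the flag gives an equivariant Borel map from $\partial\mathcal P$ to a finite union of Grassmannians $S/Q$. Push $T'$ forward and apply Lemma 4 to each Grassmannian. It follows that $\mu|_{X_0}$ is a multiple of $dx$. But $dx$ is ergodic for $a_t$ by Moore's theorem, so $dx(X_0)=0$. Hence $\mu(X_0)=0$.

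(b) The set in question is Borel and invariant. Fix $c_0\in\partial\mathcal P$. For $z$ in this set, let $p_i(z)$ be the normalization of the finite nonzero measure
$$\int_Se^{-|s|/i}w(s^{-1}z)\,\delta_{sc_0}\,ds .$$
The triangle inequality gives $e^{-2|s|/i}sp_i(z)\le p_i(sz)\le e^{2|s|/i}sp_i(z)$. Now apply (a). ∎

### 3.3. Components of zero entropy

Choose a compact symmetric neighbourhood $\mathcal U$ of $1$ in $G$ such that, for each $x\in X$, the map $g\mapsto xg$ is injective on $\bigcup_{|k|\le1}a_k\mathcal Ua_{-k}$. Put $\mathcal U_N=\bigcap_{|k|\le N}a_k\mathcal Ua_{-k}$, with $k$ ranging over integers. The off-diagonal blocks of elements of $\mathcal U_N$ are $O(e^{-N})$.

**Lemma 6.** *There is $C$ such that, for $R\ge1$, $N\ge CR$ and $x,x_0\in X$, the set $\{s\in S:|s|\le R,\ xs\in x_0\mathcal U_N\}$ is covered by at most $CR^d$ left translates of a fixed compact subset of $S$.*

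*Proof.* Write $x_0=\Gamma g$ with $g$ in a fixed compact set. Fix one element $s_0$ of the set, with $xs_0=x_0u_0$ and $u_0\in\mathcal U_N$. Any other element $s$, with $xs=x_0u$, gives
$$\gamma=gu_0s_0^{-1}su^{-1}g^{-1}\in\Gamma .$$
These elements have norm at most $e^{O(R)}$. They lie within $e^{O(R)-N}$ of the proper subalgebra $g(M_m(\mathbb R)\oplus M_{d-m}(\mathbb R))g^{-1}$. Both statements also hold for products of at most $d^2$ of them.

Take any $d^2$ such products. The determinant of their coordinates in a $\mathbb Z$-basis of $\mathcal O$ is an integer of size at most $e^{O(R)-N}$, so it vanishes if $C$ is large. These products span the $\mathbb Q$-algebra generated by the elements $\gamma$. That algebra is therefore proper, and so it is a field of degree at most $d$.

The $\gamma$ are units of this field, and their logarithmic embeddings have size $O(R)$. If two of them have logarithmic embeddings in the same unit cube, their quotient is an algebraic integer of degree at most $d$ with bounded conjugates. A field contains $O_d(1)$ such numbers. So there are $O(R^d)$ elements $\gamma$.

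Each $\gamma$ confines $s$ to a left translate of $\mathcal U$, and hence to a left translate of $S\cap\mathcal U^2$. ∎

**Proposition 7.** *The set $\mathcal Z_1$ of measures in $\mathcal Z$ with zero entropy is $\hat\mu$-null.*

*Proof.* Otherwise $\mu_1=\int_{\mathcal Z_1}z\,d\hat\mu$ is a nonzero invariant measure of zero entropy. Choose a finite Borel partition of $X$ such that $x'\in x\mathcal U$ whenever $x$ and $x'$ lie in the same cell. If $xa_k$ and $x'a_k$ lie in the same cell for all $|k|\le N$, then $x'\in x\mathcal U_N$, by induction and the choice of $\mathcal U$.

Apply the Shannon–McMillan–Breiman theorem to $a_1$ and $a_{-1}$, followed by Egorov's theorem. We obtain a compact set $E$ with $\mu_1(E)>0$ that meets only $e^{o(N)}$ cells of the $N$-step forward refinement, and likewise for the backward refinement. Hence $E$ is covered by $e^{o(N)}$ sets $x_i\mathcal U_N$.

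Put $E'=\{xs:x\in E,\ |s|\le1\}$ and $w(z)=z(E')$. By Lemma 6, with $N$ a fixed large multiple of $R$,
$$\int_{|s|\le R}w(s^{-1}z)\,ds=\int_X\operatorname{vol}\{s:|s|\le R,\ xs\in E'\}\,dz(x)\le e^{o(R)} .$$
Also $w(s^{-1}z)\ge z(E)$ for $|s|\le1$. Lemma 5(b) shows that $z(E)=0$ for $\hat\mu$-almost every $z\in\mathcal Z$. This contradicts $\mu_1(E)>0$. ∎

### 3.4. A convex function attached to an invariant measure

Let $V=M_{m\times(d-m)}(\mathbb R)$, with its standard inner product. Matrices of size $m$ act on $V$ by left multiplication. For $u\in V$ write
$$x+u=\begin{pmatrix}1&u\\0&1\end{pmatrix}\cdot x .$$
Then $s\cdot(x+u)=s\cdot x+su$ and $a_t\cdot(x+u)=a_t\cdot x+e^tu$. The $V$-orbits are the unstable leaves of the flow.

Let $z$ be a probability measure on $X$, and let $q$ be a positive definite symmetric operator on $V$. Take independent random variables $x\sim z$ and $\xi\sim\mathcal N(0,q^{-1})$, and put $y=x+\xi$. Let $\theta_y$ be the conditional law of $\xi$ given $y$, with mean $b(y)$ and covariance $\Phi(y)$. Define
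$$M_z(q)=\mathbb E\,\Phi .$$
This is Borel in $(z,q)$, because
$$\langle M_z(q)u,u\rangle=\inf_{\phi\in C(X,\mathbb R)}\mathbb E\big(\langle\xi,u\rangle-\phi(y)\big)^2 .$$

We record how $b$ and $\Phi$ vary along orbits when $q=1$. The law of $(y+u,\xi+u)$ has density $e^{\langle u,\xi\rangle-|u|^2/2}$ with respect to that of $(y,\xi)$. So the law of $y$ is $V$-quasi-invariant. Moreover, for each $u$ and almost every $y$, the translate of $\theta_{y-u}$ by $u$ is proportional to $e^{\langle u,\cdot\rangle}\theta_y$.

An almost everywhere equivariant map to a standard Borel space has a strictly equivariant version on an invariant conull set [Zi, Proposition B.5]. We may therefore assume that this relation holds for all $u$, on a $V$-invariant conull set. With $\Lambda_y(u)=\log\int e^{\langle u,\xi\rangle}d\theta_y(\xi)$, it gives
$$b(y-u)+u=\nabla\Lambda_y(u),\qquad\Phi(y-u)=\nabla^2\Lambda_y(u).$$
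Thus $b$ is smooth along orbits and $\nabla b=1-\Phi$. Its higher derivatives are, up to sign, conditional cumulants of $\xi$, so they have moments of all orders.

**Lemma 8.** *The map $M_z$ is $C^1$, and for every symmetric operator $B$ on $V$,*
$$dM_z(q)[B]=-\mathbb E[\Phi B\Phi].\tag{8}$$

*Proof.* By a linear change of variables in $V$, assume $q=1$. Put $r=\xi-b(y)$. Replacing $q$ by $1+B$ multiplies the joint law of $(y,\xi)$ by
$$J=\det(1+B)^{1/2}e^{-\langle B\xi,\xi\rangle/2}=1-\tfrac12\big(\langle B\xi,\xi\rangle-\operatorname{tr}B\big)+O(\|B\|^2).$$
The estimate holds in any fixed $L^p$, $p<\infty$, as $B\to0$.

Under the new law, the conditional mean of $r$ is $r_0=\mathbb E[(J-1)r\mid y]/\mathbb E[J\mid y]$. By conditional Cauchy–Schwarz,
$$\mathbb E[J|r_0|^2]\le\mathbb E\big[(J-1)^2|r|^2/J\big]=O(\|B\|^2).$$
Therefore
$$M_z(1+B)=M_z(1)-\tfrac12\mathbb E\big[(\langle B\xi,\xi\rangle-\operatorname{tr}B)\,rr^{\mathsf T}\big]+O(\|B\|^2).$$

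Integrate by parts twice in $\xi$, with $x$ fixed. Since $\nabla_\xi r=\Phi$, the expectation becomes
$$\mathbb E\sum_{i,k}B_{ik}\partial_i\partial_k(rr^{\mathsf T})=\mathbb E\big[2\Phi B\Phi+hr^{\mathsf T}+rh^{\mathsf T}\big],$$
where $h=-\sum B_{ik}\partial_i\partial_kb(y)$. The last two terms have mean zero because $\mathbb E[r\mid y]=0$. This proves (8). The quadratic error bound is locally uniform in $q$, so the derivative is continuous. ∎

The expression $\mathbb E\operatorname{tr}(\Phi B\Phi B')$ is symmetric in $B$ and $B'$. So the one-form $B\mapsto\operatorname{tr}(M_z(q)B)$ on the positive definite cone is closed. Let $F_z$ be its primitive with $F_z(1)=0$.

Realize $\mathcal P$ as the positive definite $m\times m$ matrices of determinant one, with $o=1$ and $s\cdot q=s^{-\mathsf T}qs^{-1}$. Put $f_z=F_z|_{\mathcal P}$. It is $C^2$ on $\mathcal P$ and Borel in $z$.

If $g\in S$ or $g=a_t$, acting linearly on $V$ as above, the definition gives
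$$M_{gz}(g^{-\mathsf T}qg^{-1})=gM_z(q)g^{\mathsf T}.$$
Hence
$$f_{sz}(s\cdot q)=f_z(q)+\text{a constant independent of }q .\tag{9}$$
If $z$ is $a_t$-invariant, we also get $M_z(cq)=c^{-1}M_z(q)$ for $c>0$. Differentiating at $c=1$, $q=1$ and using (8) gives
$$\mathbb E\,\Phi=\mathbb E\,\Phi^2 .\tag{10}$$
For a symmetric traceless $m\times m$ matrix $B$, it follows that
$$\frac{d^2}{dt^2}f_z(e^{tB})\Big|_{t=0}=\mathbb E\operatorname{tr}(\Phi B^2)-\mathbb E\operatorname{tr}(\Phi B\Phi B)=\tfrac12\,\mathbb E\|[\Phi,B]\|_{\mathrm{HS}}^2 .\tag{11}$$
By (9) and (11), $f_z$ is geodesically convex for every $a_t$-invariant $z$.

**Lemma 9.** *If $z\in\mathcal Z$ has positive entropy, the set of minima of $f_z$ is contained in a flat of $\mathcal P$.*

*Proof.* We may assume that the set is nonempty and, by (9), that it contains $1$. We work at $q=1$.

First we show that $M_z(1)\ne0$. Otherwise, for $x$ in a $z$-conull set, $b(x+\xi)=\xi$ for Lebesgue-almost every $\xi$. If $x$ and $x+u$ both lie in this set, then $u=0$. So the leafwise measures of $z$ on the unstable leaves are trivial. This implies zero entropy [EL, Theorem 7.6], a contradiction.

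Let $e^B$ and $e^C$ be minima. It suffices to show that $[B,C]=0$, so suppose otherwise.

By convexity, $f_z$ is constant on the geodesic segments from $1$ to $e^B$ and to $e^C$. By (11), $\Phi$ commutes with $B$ and $C$ almost surely. By quasi-invariance, Fubini and continuity, for almost every $y$ the Hessian of $\Lambda_y$ commutes with $B$ and $C$ at every point of $V$.

Hence $B$ and $C$ can be moved from one argument to another in the symmetric trilinear form $\chi=\nabla^3\Lambda_y$. This gives
$$\chi(BCu,u',u'')=\chi(u,Bu',Cu'')=\chi(CBu,u',u'').$$
So $\chi$ vanishes when one argument lies in $V_0=[B,C]V$.

The subspace $V_0$ is $\Phi$-invariant, and we have just shown that $\Psi=\Phi|_{V_0}$ is constant along almost every $V$-orbit. Thus $\Psi$ is both a function of $y$ and a function of $x$. In particular it is independent of $\xi$.

For $u\in V_0$ and $\phi\in C^1(X)$, the decomposition of variance and Gaussian integration by parts now give
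$$\mathbb E[\langle b,u\rangle^2\mid\Psi]=\langle(1-\Psi)u,u\rangle,\qquad\mathbb E[\partial_u\phi(y)\mid\Psi]=\mathbb E[\langle b,u\rangle\phi(y)\mid\Psi].\tag{12}$$
By separability, these hold almost surely for all $u$ and $\phi$ simultaneously. The first identity gives $0\le\Psi\le1$. Together with (10), this shows that $\Psi$ is almost surely an orthogonal projection.

Let $e$ be the orthogonal projection of $\mathbb R^m$ onto the image of $[B,C]$, and let $k>0$ be its rank. Since $1$ is a critical point of $f_z$, we have $\operatorname{tr}(M_z(1)(e-k/m))=0$. Thus
$$\mathbb E\operatorname{tr}\Psi=\frac km\operatorname{tr}M_z(1)>0 .$$
So with some probability $c>0$ there is a vector $u\ne0$ with $\Psi u=u$. For almost every such value of $\Psi$, (12) shows that the conditional law of $y$ is invariant under the unipotent group $\mathbb Ru$. By Lemma 3 this law is $dx$.

The law of $y$ therefore dominates $c\,dx$, and so does the law of $a_t\cdot y=a_t\cdot x+e^t\xi$. Letting $t\to-\infty$ gives $z\ge c\,dx$. By ergodicity $z=dx$, contradicting $z\in\mathcal Z$. ∎

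### 3.5. Proof of Theorem D

By Proposition 7, it remains to treat the measures $z\in\mathcal Z$ of positive entropy. Divide them into two invariant sets, according to whether $f_z$ attains its minimum. These sets and the maps defined below are Borel, since $f_z(q)$ is Borel in $z$ and continuous in $q$.

*The minimum is attained.* Put $w(z)=1$ if $z$ has positive entropy and $f_z$ has a minimum within distance $1$ of $o$. Put $w(z)=0$ otherwise. By (9), the condition $w(s^{-1}z)=1$ means that $z$ has positive entropy and $so$ is within distance $1$ of a minimum of $f_z$.

By Lemma 9 these points $so$ lie in the unit neighbourhood of a flat, which has polynomial volume growth. They form a set of positive volume whenever a minimum exists. Lemma 5(b) shows that the first set is null.

*The minimum is not attained.* Let $q_i(z)$ be the unique minimizer of
$$f_z+\tfrac1{2i}\operatorname{dist}(o,\cdot)^2 .$$
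Any limit point of $q_i(z)$ in $\mathcal P$ would minimize $f_z$, so $q_i(z)\to\infty$.

For a continuous convex function on a Hadamard space, this minimizer depends $1$-Lipschitzly on the centre $o$. This is nonexpansiveness of the resolvent [Ba, Theorem 2.2.22]. Together with (9), it gives
$$\operatorname{dist}(q_i(sz),\,s\cdot q_i(z))\le|s| .$$

Let $p_i(z)$ be the Dirac mass at the endpoint of the ray from $o$ through $q_i(z)$. If a sequence in $\mathcal P$ converges to a boundary point, then every sequence at bounded distance from it converges to the same point. Hence $p_i(sz)-sp_i(z)\to0$. Lemma 5(a) shows that the second set is null.

Thus $\hat\mu(\mathcal Z)=0$, and $\mu$ is a multiple of $dx$. ∎

## 4. Two complements

**An $A$-invariant lift need not exist when $I\ne\emptyset$.** Let $Y=Y_1\times Y_2$ be a product of compact hyperbolic surfaces, where $Y_2$ is defined by a finite-index subgroup of a triangle reflection group. Let $\phi$ be the normalized eigenfunction on $Y_2$ obtained by odd reflection of a Dirichlet eigenfunction of the triangle. Take $\psi_n=\phi_n\otimes\phi$, where the eigenvalues of $\phi_n$ tend to infinity.

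An $A$-invariant lift of a limit would give a probability measure invariant under the geodesic flow of $Y_2$ and projecting to $|\phi|^2dy$. Every geodesic meets the sides of the tiling at bounded time intervals. Such a measure therefore gives mass $\gg\epsilon$ to their $\epsilon$-neighbourhood. But $\phi$ vanishes on the sides, so this mass is $O(\epsilon^3)$, a contradiction.

**Sequences as in Theorem B exist.** Let $\lambda_0\in\mathfrak a$ be dominant and orthogonal to exactly one simple root $\alpha_0$. Let $r$ be the number of positive roots. Let $q_1,\dots,q_{d-1}$ be homogeneous generators of the $W$-invariant polynomials. For $t\ge1$ put
$$p_j(\lambda)=t^{1-\deg q_j}\big(q_j(\lambda)-q_j(t\lambda_0)\big)\quad(j\ge1),\qquad p_0(\lambda)=t^{2-2r}\prod_{\alpha>0}(\lambda,\alpha)^2 .$$
Then $|p_j(t\lambda_0+\xi)|\ll(1+|\xi|)^{O(1)}$ for all $j\ge0$, uniformly in $t$. Let $\mathcal D_j$ be the invariant differential operator with eigenvalue $p_j(\lambda)$ at the parameter $i\lambda$.

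Let $h\ge0$ be the Fourier transform of a nonzero smooth function on $\mathfrak a$ with small support. By the spherical Paley–Wiener theorem, $\sum_{w\in W}h(w\lambda-t\lambda_0)$ is the spherical transform of a smooth function $u_t$ supported in a fixed small ball of $G/K$. We embed this ball isometrically in $Y$.

The Plancherel density is proportional to $\prod_{\alpha>0}\lambda_\alpha\tanh(\pi\lambda_\alpha)$, where $\lambda_\alpha=(\lambda,\alpha)/(\alpha,\alpha)$. Plancherel's theorem on $G/K$ therefore gives, for large $t$,
$$\|u_t\|^2\gg t^{r-1},\qquad\|\mathcal D_ju_t\|^2\ll t^{r-1}.$$

Expanding $u_t$ in eigenfunctions on $Y$, we find a parameter $i\lambda_t$, with $\lambda_t\in\mathfrak a_{\mathbb C}$, such that $\sum_j|p_j(\lambda_t)|^2=O(1)$. The bounds for $j\ge1$ imply that $\lambda_t/t\to\lambda_0$ after applying elements of $W$. The bound for $j=0$ then gives $(\lambda_t,\alpha_0)=O(1)$, as required.
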